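\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\lp}{\mathsf{LP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cost}{cost}
\setlist{itemsep=0pt,topsep=4pt}

\begin{document}

\title{Cutting the Short Paths: Subpolynomial Approximations for Length-Bounded Cut and Negative Cycle Deletion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Length-Bounded Cut problem we must delete a cheapest set of edges or vertices so that the distance from $s$ to $t$ exceeds a given bound $L$. The problem dates from the 1970s. In terms of the number of vertices, the best published approximation ratios are $O(n^{2/3})$ for edges and $O(\sqrt n)$ for vertices [Baier et al., ICALP~'06], and they match the integrality gap of the standard LP.

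We give a randomized polynomial-time $2^{O(\sqrt{\log n})}$-approximation. It applies to directed and undirected graphs with arbitrary costs, and it respects the length bound exactly. Up to polylogarithmic factors, the ratio is also subpolynomial in $k$, the smaller of $L$ and the size of an optimal solution: it is at most $(\log n)^{O(1)}\,2^{O(\sqrt{\log k\,\log\log n})}$.

Our algorithm works for the more general problem of deleting a cheapest set of arcs that meets every negative cycle, or equivalently, of making a system of difference constraints feasible. There we lose one more factor, logarithmic in the largest weight. The algorithm rounds an LP that has a local distribution for every three vertices.
\end{abstract}

\section{Introduction}

Consider a network with two terminals $s$ and $t$. Destroying all $s$--$t$ paths at minimum cost is the Minimum Cut problem, which can be solved exactly. Often only the short paths matter, and it is enough to destroy those of length at most $L$. This is the \emph{Length-Bounded Cut} problem (LBC), studied since the work of Ad\'amek and Koubek~\cite{AK71} and of Lov\'asz, Neumann-Lara and Plummer~\cite{LNP78}.

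Much less is known about LBC than about most other cut problems. For unit lengths and costs, Baier et al.~\cite{BEH10} gave an $O(\min\{L,n/L\})$-approximation for vertex cuts and an $O(\min\{L,n^2/L^2,\sqrt m\})$-approximation for edge cuts. In the worst case these ratios are $O(\sqrt n)$ and $O(n^{2/3})$. On the other side, Lee~\cite{Lee17} ruled out constant ratios under the Unique Games Conjecture. Kolman~\cite{Kol17} posed the problem of narrowing this gap. In particular, these results leave open whether the right ratio is polynomial in $n$. We show that it is not.

\subsection{Integrality gaps and potentials}

The standard LP gives each edge a value $x_e\ge0$ and requires every short path to have total value at least $1$. The ratios of~\cite{BEH10} match its integrality gap, and a small example shows what goes wrong. Take a directed path of $2q$ arcs of length $0$ and cost $1$. Beside each arc put an undeletable arc of length $1$, and let $L=q-1$. We must delete $q$ arcs. The LP pays only $2$, by setting $x_e=1/q$ on the deletable arcs, because it does not see that one deletion adds just $1$ to the distance.

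A solution can instead be described by a \emph{potential}, the distance from $s$ after the deletions. The edges we pay for are those along which the potential rises by more than the length. Kolman~\cite{Kol17} pointed out this formulation and asked whether labeling problems of this kind have good approximations. We use its relaxation with a distribution of labels for every three vertices, a constant level of the Sherali--Adams hierarchy~\cite{SA90}.

\subsection{Problem Definitions and Reductions}

Costs are nonnegative rationals or $\infty$, and we assume that a solution of finite cost exists. We write $N\ge4$ for the total number of vertices and edges. In a simple graph on $n$ vertices, $\log N=O(\log n)$. Paths and cycles are simple, and $\log$ has base $2$.

\begin{definition}
In \emph{Length-Bounded Cut} (LBC) we are given a directed or undirected graph with nonnegative integer edge lengths, terminals $s,t$, an integer $L\ge1$, and costs either on the edges or on the non-terminal vertices. The goal is to delete a cheapest set of edges (respectively, vertices) so that no $s$--$t$ path of length at most $L$ remains.
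\end{definition}

\begin{definition}
In \emph{Negative Cycle Deletion} (NCD) we are given a directed multigraph $G=(V,E)$ with arc costs and integer weights $w_e\in[-W,W]$, where $W\ge1$. The goal is to find a cheapest $F\subseteq E$ such that $G-F$ has no cycle of negative weight.
\end{definition}

For a function $f:V\to\R$ and an arc $e=(u,v)$, define the \emph{excess}
\[
\ex_e(f)=\max\{0,\ f(v)-f(u)-w_e\}.
\]
We say that $f$ \emph{satisfies} $e$ if $\ex_e(f)=0$. Summing around a cycle $C$ gives
\begin{equation}\label{eq:cycle}
w(C)\ \ge\ -\sum_{e\in C}\ex_e(f).
\end{equation}
A graph has no negative cycle if and only if some function satisfies all its arcs. So NCD is the problem of discarding a cheapest set of inequalities $f(v)-f(u)\le w_e$ to make the rest feasible. Negative loops must be deleted and other loops can be ignored, so we assume there are no loops.

We also treat \emph{DAG Vertex Deletion} (DVD), where we delete a cheapest set of vertices from an acyclic digraph so that no path has more than $L$ vertices. The following routine lemma is proved in Appendix~\ref{app:red}.

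\begin{lemma}\label{lem:red}
An instance of LBC or DVD can be turned in polynomial time into an instance $H$ of NCD with $O(N)$ vertices and arcs and with $W=L+1$. Solutions of finite cost can be converted in both directions, and their cost and cardinality grow by a factor of at most $2$. For LBC with unit lengths and for DVD, every set $F$ of finite-cost arcs also satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item If $H-F$ has no negative cycle, then all its paths have weight at least $-(L+1)$.
\item If $H-F$ has a negative cycle, then it has one with at most $L+1$ arcs of finite cost.
\end{enumerate}
\end{lemma}

\subsection{Our Results and Techniques}

Our algorithms are randomized. They always return a feasible solution within the stated ratio, and they run in expected polynomial time.

\begin{theorem}\label{thm:lbc}
DVD and all variants of LBC with unit lengths can be approximated, for arbitrary costs, within a factor
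\[
\min\Bigl\{2^{O(\sqrt{\log N})},\ \ (\log N)^{O(1)}\,2^{O(\sqrt{\log L\,\log\log N})}\Bigr\}.
\]
\end{theorem}

In particular, these problems are not NP-hard to approximate within $N^\eps$ for any $\eps>0$, unless $\mathsf{NP}=\mathsf{ZPP}$. For general weights we obtain a ratio that depends on the size of the optimal solution.

\begin{theorem}\label{thm:ncd}
NCD can be approximated within a factor
\[
\log(NW)\cdot\min\Bigl\{2^{O(\sqrt{\log N})},\ \ (\log N)^{O(1)}\,2^{O(\sqrt{\log k\,\log\log N})}\Bigr\},
\]
where $k\ge1$ is the number of arcs in an optimal solution. The algorithm does not need to know $k$.
\end{theorem}

By Lemma~\ref{lem:red}, Theorem~\ref{thm:ncd} also holds for DVD and for LBC with arbitrary lengths, with $W=L+1$. The second term in the minimum is at most $k^{\eps}(\log N)^{O(1/\eps)}$ for every $\eps\in(0,1)$.

Both theorems follow from one rounding theorem, proved in Section~\ref{sec:round}. The LP gives each vertex $v$ a random label $X_v$. The mean labeling $v\mapsto\E X_v$ has small total excess, but that excess may be spread over all arcs, and we pay for an arc in full however small its excess is. We therefore have to concentrate the excess on few arcs without creating any on undeletable arcs.

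To do this we use only operations that are monotone and commute with adding a constant. Such operations preserve every difference constraint that their inputs satisfy. We introduce a family of statistics of the differences $X_v-X_c$, indexed by a probability and a scale. The main lemma says that each statistic is locally a mixture of two others: one has a much smaller scale, and the other has a much smaller probability and a correspondingly small coefficient. A random staircase turns the small coefficient into a small probability of being used. After at most $I$ steps of the first kind or $J$ steps of the second, no more rounding is needed. The main loss is the number $\binom{I+J}{I}$ of ways to interleave these steps.

Some ingredients are borrowed. Our statistics are capped versions of the conditional value-at-risk, in the variational form of Rockafellar and Uryasev~\cite{RU00}. We glue local functions together using the exponential shifts of Miller, Peng and Xu~\cite{MPX13}. Large weights are handled by scaling with reduced weights, as in shortest path algorithms~\cite{Gol95}.

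\subsection{Related Work}

Mahjoub and McCormick~\cite{MM10} studied the flow--cut gap for paths of bounded length. Chlamt\'a\v{c} and Kolman~\cite{CK20} improved the ratio $\lceil (L-1)/2\rceil$ for vertex cuts when $L$ is fixed. Kolman~\cite{Kol17} gave an $O(\mathrm{tw}\sqrt{\log \mathrm{tw}})$-approximation for vertex cuts in graphs of treewidth $\mathrm{tw}$. For constant $L$, Lee~\cite{Lee17} proved Unique Games hardness of $\Omega(L)$ for vertex cuts and $\Omega(\sqrt L)$ for undirected edge cuts. So, under that conjecture, some dependence on $N$ is necessary in the second bound of Theorem~\ref{thm:lbc}. The budgeted version is known as shortest path interdiction~\cite{KBB08}. Work on length-constrained expanders avoids the flow--cut gap by lengthening edges fractionally (see~\cite{BHHT25}), whereas we have to delete them.

NCD is also called Negative Directed Feedback Arc Set. Its parameterized complexity was studied by B\'erczi et al.~\cite{BGMM22}, and that of the complementary maximization problem by Fichte et al.~\cite{FGJ26}. When all weights are $-1$ it is Directed Feedback Arc Set, which has an $O(\log n\log\log n)$-approximation~\cite{Sey95,ENSS98}. A recent preprint~\cite{OAI26} shows that the equivalent vertex version is NP-hard to approximate within any constant. We know of no published subpolynomial ratio for NCD. For DVD, an $(L+1)$-approximation is immediate, and Svensson~\cite{Sve13} showed that it is optimal for constant $L$ under the Unique Games Conjecture.

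\section{The relaxation and an idealized case}\label{sec:lp}

Fix a graph with integer weights and an integer $D\ge1$. An \emph{LP solution of range $D$} consists of a probability distribution on labelings $(X_v)_{v\in S}\in\{0,\dots,D\}^S$ for every $S\subseteq V$ with $|S|\le3$, such that these distributions agree on common subsets. For an arc $e=(u,v)$ put
\[
x_e=\Pr[X_v-X_u>w_e].
\]
LP solutions form a polytope described by $\mathrm{poly}(N,D)$ variables and constraints, and each $x_e$ is a linear function on it. No argument below uses more than three labels at a time.

\begin{claim}\label{clm:relax}
Suppose that $G-F$ has no negative cycle and that all its paths have weight at least $-D$. Then there is an LP solution of range $D$ with $x_e=0$ for all $e\notin F$.
\end{claim}
\begin{proof}
Let $X_v$ be $D$ plus the least weight of a path in $G-F$ that ends at $v$, where the path with no arcs is allowed. This deterministic labeling takes values in $\{0,\dots,D\}$ and satisfies every arc outside $F$.
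\end{proof}

The rest of this section is intuition and is not used in the proofs. Suppose that for $v$ near a center $c$, the difference $X_v-X_c$ has a fixed value $a(v)$, except that with probability $p(v)\le1/\kappa$ it is larger by $M$. Its mean is $a+pM$. The mean of its top $1/\kappa$ fraction is $b=a+\kappa pM$. So the mean equals
\[
a+(b-a)/\kappa .
\]
If $p$ rises by $x_e$ along a tight arc $e$, the mean has excess $x_eM$ there, and $b$ has excess $\kappa x_eM$. Now replace the map $y\mapsto y/\kappa$ by a randomly shifted staircase that has slope $1$ on a $1/\kappa$ fraction of the line and is flat elsewhere. The values barely change. But along $e$ the new function usually behaves like $a$, and it behaves like $b$ only with probability about $1/\kappa$. The excess has become $\kappa$ times larger and $\kappa$ times rarer. Repeating this for $b$ should concentrate it completely.

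There are two difficulties. First, the description holds only near $c$, so functions from many centers have to be glued together. Second, in general there is no fixed value $a(v)$. We use a statistic with a smaller cap in its place, and this statistic has a smaller excess of its own, which must be rounded too.

\section{Rounding algorithm for arbitrary LP solutions}\label{sec:round}

In this section we prove the following theorem.

\begin{theorem}\label{thm:round}
For every integer $1\le k\le N^2$ there is an efficiently computable number
\begin{equation}\label{eq:beta}
1\le\beta\le\min\Bigl\{2^{O(\sqrt{\log N})},\ \ (\log N)^{O(1)}\,2^{O(\sqrt{\log k\,\log\log N})}\Bigr\}
\end{equation}
with the following property. Let a graph with at most $N$ vertices and arcs be given, together with an LP solution of range $D$, and put $\tau=D/(16k\beta)$. Then we can sample in polynomial time a function $\psi:V\to\R$ such that for every arc $e$:
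\begin{enumerate}[label=(\alph*)]
\item if $x_e=0$, then $\psi$ always satisfies $e$;
\item $\E\min\{1,\ex_e(\psi)/\tau\}\le\beta\,(x_e+1/N)$.
\end{enumerate}
\end{theorem}

\subsection{Preprocessing}

Let $\ell=\lceil\log N\rceil$ and $\eta=1/(100\ell)$. Let $\kappa\ge\eta^{-2}$ be an integer, to be chosen at the end, and put
\[
I=20+2\lceil\log_\kappa k\rceil,\qquad J=\lceil\log_\kappa N\rceil,\qquad \beta=\kappa^7\binom{I+J}{I}.
\]
Then $J\le\ell$ and $I+J\le20+5\ell\le1/\eta$. A \emph{level} is a pair $(i,j)$ with $0\le i\le I$ and $0\le j\le J$. It is \emph{terminal} if $i=I$ or $j=J$. Otherwise its \emph{children} are $(i+1,j)$ and $(i,j+1)$. The parameters of a level are
\[
\theta_{ij}=\frac{(1-\eta)^{i+j}}{2\kappa^{j}},\qquad R_i=\frac{4D}{\eta\kappa^{i}},\qquad M_i=\kappa R_i,\qquad \Delta_i=\frac{\eta^2R_i}{4\kappa},\qquad z_i=\frac{\Delta_i}{\kappa}.
\]
Note that $M_{i+1}=R_i$ and $\Delta_{i+1}=z_i$, and that $\Lambda:=M_i/z_i=4\kappa^3/\eta^2$ does not depend on $i$. We will also need
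\begin{equation}\label{eq:tau}
M_I\le\tau .
\end{equation}
Indeed, $\binom{I+J}{I}\le(J+1)^I\le\kappa^{I/2}$ and $k\le\kappa^{I/2-10}$, so $16k\beta\le\kappa^{I-2}$, while $M_I=4D\kappa^{1-I}/\eta\le D\kappa^{2-I}$.

Write $[y]_M=\min\{\max\{y,0\},M\}$. This function of $y$ is nondecreasing, $1$-Lipschitz and subadditive.

\begin{definition}
Let $Y$ be a random variable with finitely many values. A pair $(t,r)\in\R\times[0,R_i]$ is \emph{admissible} for $Y$ at level $(i,j)$ if
\[
\E\,[Y-t]_{M_i}\le\theta_{ij}\,r .
\]
Let $\rho_{ij}(Y)$ be the minimum of $t+r$ over admissible pairs. We call $Y$ \emph{tame} at level $(i,j)$ if some minimizing pair has $r\le\eta R_i$.
\end{definition}

The minimum exists: the admissible pairs form a nonempty closed set, and $t$ is bounded below on it because $\theta_{ij}R_i<M_i$. Since $\E[Y-t]_{M_i}$ is piecewise linear in $t$, we can compute $\rho_{ij}(Y)$ and test tameness in polynomial time.

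\begin{claim}\label{clm:basic}
Let $Y$ and $Z$ be jointly distributed, and fix a level $(i,j)$.
\begin{enumerate}
\item The constant $0$ is tame, and $\rho_{ij}(0)=0$.
\item If $|Y|\le D$ always, then $Y$ is tame at level $(0,0)$.
\item If $Y\le t$ always, then $\rho_{ij}(Z+Y)\le\rho_{ij}(Z)+t$.
\item If $Z$ is tame and $(t,r)$ is admissible for $Y$ with $r\le(1-\eta)R_i$, then $\rho_{ij}(Z+Y)\le\rho_{ij}(Z)+t+r$.
\end{enumerate}
\end{claim}
\begin{proof}
1. The pair $(0,0)$ is admissible. Any admissible pair has $[-t]_{M_i}\le\theta_{ij}r<M_i$, so $-t\le r$.

2. The pair $(D,0)$ is admissible, so a minimizing pair has $t+r\le D$, and hence $Y-t\ge r-2D$. Therefore $[r-2D]_{M_0}\le r/2<M_0$. This gives $r\le4D=\eta R_0$.

3 and 4. Let $(t_0,r_0)$ be a minimizing pair for $Z$, with $r_0\le\eta R_i$ in item 4. In item 3 put $r=0$. In both cases $r_0+r\le R_i$, so $(t_0+t,r_0+r)$ is admissible for $Z+Y$ by subadditivity of $[\cdot]_{M_i}$.
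\end{proof}

The next lemma is the heart of the proof. It bounds the increments of one statistic by a mixture of its two children. It also shows that when this bound is nearly tight, the children can be treated in the same way.

\begin{lemma}\label{lem:split}
Let $(i,j)$ be a non-terminal level, and let $Y,Z$ be jointly distributed with $Z$ tame at level $(i,j)$. Put $a=\rho_{i+1,j}(Y)$, $b=\rho_{i,j+1}(Y)$ and
\[
\sigma=\rho_{ij}(Z)+a+\frac{[b-a]_{M_i}}{\kappa}-\rho_{ij}(Z+Y).
\]
Then $\sigma\ge0$. If $\sigma\le\Delta_i$, then $Y$ is tame at both children of $(i,j)$.
\end{lemma}
\begin{proof}
Write $\theta,R,M$ for the parameters of $(i,j)$, and let $\theta'=(1-\eta)\theta$. Take minimizing pairs $(t_1,r_1)$ and $(t_2,r_2)$ for $Y$ at levels $(i+1,j)$ and $(i,j+1)$. Thus $a=t_1+r_1$, $b=t_2+r_2$, and
\begin{equation}\label{eq:children}
\E[Y-t_1]_R\le\theta'r_1,\quad r_1\le R/\kappa,\qquad\qquad \E[Y-t_2]_M\le\theta'r_2/\kappa,\quad r_2\le R.
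\end{equation}
Since $[y]_R\le[y]_M$, the pair $(t_2,r_2/\kappa)$ is admissible at level $(i+1,j)$. So $a\le t_2+r_2/\kappa$, that is, $b-a\ge(1-1/\kappa)r_2\ge0$. Let $d=[b-a]_M$. As $r_2\le M$, we get
\begin{equation}\label{eq:d}
d\ge(1-1/\kappa)\,r_2 .
\end{equation}

Define $r=\E[Y-t_1]_M/\theta$. From $[y]_M\le\kappa[y]_R$ and~\eqref{eq:children} we obtain $r\le(1-\eta)R$. We claim that also
\begin{equation}\label{eq:r}
r\le(1-\eta)r_1+(1-\eta/2)\,d/\kappa .
\end{equation}
If $d=M$, this follows from $r\le(1-\eta)R=(1-\eta)d/\kappa$. Otherwise $d=b-a$. Let $q=\max\{0,t_2-t_1-R\}$. Then, pointwise,
\[
[Y-t_1]_M\le[Y-t_1]_R+q\cdot\mathbf 1\{Y>t_1+R\}+[Y-t_2]_M .
\]
By~\eqref{eq:children}, $\Pr[Y>t_1+R]\le\theta'r_1/R\le\theta'/\kappa$. Taking expectations gives
\[
r\le(1-\eta)\bigl(r_1+(q+r_2)/\kappa\bigr).
\]
Since $t_1+R\ge a$, we have $q+r_2\le\max\{r_2,b-a\}$, which is at most $d/(1-1/\kappa)$ by~\eqref{eq:d}. Finally, $(1-\eta)/(1-1/\kappa)\le1-\eta/2$ because $1/\kappa\le\eta/2$. This proves~\eqref{eq:r}.

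By Claim~\ref{clm:basic}(4), $\rho_{ij}(Z+Y)\le\rho_{ij}(Z)+t_1+r$. Together with~\eqref{eq:r} and~\eqref{eq:d}, this gives
\[
\sigma\ \ge\ r_1+\frac d\kappa-r\ \ge\ \eta r_1+\frac{\eta d}{2\kappa}\ \ge\ \eta r_1+\frac{\eta r_2}{4\kappa}\ \ge\ 0 .
\]
If $\sigma\le\Delta_i=\eta^2R/(4\kappa)$, it follows that $r_1\le\eta R/\kappa=\eta R_{i+1}$ and $r_2\le\eta R_i$.
\end{proof}

For every level and all $c,v\in V$ we compute
\[
h^{ij}_c(v)=\rho_{ij}(X_v-X_c),\qquad T^{ij}_c=\{v\in V:\ X_v-X_c\text{ is tame at level }(i,j)\}.
\]
For a non-terminal level we also define
\[
P^{ij}_c(v)=h^{i+1,j}_c(v)+\frac1\kappa\bigl[h^{i,j+1}_c(v)-h^{i+1,j}_c(v)\bigr]_{M_i},\qquad Q^{ij}_c=T^{i+1,j}_c\cap T^{i,j+1}_c .
\]
By Claim~\ref{clm:basic}(1), $c\in T^{ij}_c$, $c\in Q^{ij}_c$ and $P^{ij}_c(c)=0$. Apply Lemma~\ref{lem:split} to $Z=X_{c'}-X_c$ and $Y=X_v-X_{c'}$ in the distribution of the set $\{c,c',v\}$. For all $c,v\in V$ and $c'\in T^{ij}_c$ it gives
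\begin{align}
h^{ij}_c(c')+P^{ij}_{c'}(v)&\ge h^{ij}_c(v),\label{eq:dom}\\
h^{ij}_c(c')+P^{ij}_{c'}(v)&\le h^{ij}_c(v)+\Delta_i\quad\Longrightarrow\quad v\in Q^{ij}_{c'}.\label{eq:tight}
\end{align}

\subsection{The algorithm}

For every level $(i,j)$ and every center $c\in V$ we build a random function $f^{ij}_c:V\to\R$. Levels are processed in decreasing order of $i+j$, each with fresh randomness, and each level is processed only once. The output is $\psi=f^{00}_c$ for an arbitrary $c$.

Call a level \emph{faithful} if the following hold for all $c$ and all outcomes of the random choices:
\begin{enumerate}[label=(F\arabic*)]
\item $f^{ij}_c(v)\ge h^{ij}_c(v)-\Delta_i$ for all $v\in V$;
\item $f^{ij}_c(v)\le h^{ij}_c(v)+\Delta_i$ for all $v\in T^{ij}_c$;
\item $f^{ij}_c$ satisfies every arc whose LP value is $0$.
\end{enumerate}

For the analysis, fix an arc $e=(u,v)$. For $y\ge0$ let
\[
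\Phi_{ij}(y)=\min\{1,\,y/\tau\}+(j+1)\min\{y/z_i,\,\Lambda\}.
\]
This function is nondecreasing and subadditive. It satisfies $\Phi_{ij}\le\Phi_{i+1,j}$, and it is at most $\Lambda':=1+(J+1)\Lambda$. The quantity we track is
\[
C_{ij}=\max_{c\,:\ u\in T^{ij}_c}\ \E\,\Phi_{ij}\bigl(\ex_e(f^{ij}_c)\bigr).
\]

\subsubsection{First step}

At a terminal level we do no rounding, and set $f^{ij}_c=h^{ij}_c$.

\begin{lemma}\label{lem:first}
A terminal level is faithful, and $\theta_{ij}C_{ij}\le2\kappa\Lambda'(x_e+1/N)$.
\end{lemma}
\begin{proof}
(F1) and (F2) are trivial, and (F3) is Claim~\ref{clm:basic}(3). If $j=J$, then $\theta_{ij}\le1/N$. If $\kappa x_e>(1-\eta)\theta_{ij}$, then $\theta_{ij}\le2\kappa x_e$. In both cases the bound follows from $C_{ij}\le\Lambda'$.

So assume that $i=I$ and $\kappa x_e\le(1-\eta)\theta_{ij}$. Then $r=x_eM_I/\theta_{ij}$ is at most $(1-\eta)R_I$, and $(w_e,r)$ is admissible for $X_v-X_u$. If $u\in T^{ij}_c$, Claim~\ref{clm:basic}(4) gives $\ex_e(h^{ij}_c)\le r$. By~\eqref{eq:tau}, $\Phi_{ij}(r)\le\Lambda'x_e/\theta_{ij}$.
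\end{proof}

\subsubsection{Staircase step}

Now let $(i,j)$ be a non-terminal level whose children are faithful. In this step and the next we drop the indices $i,j$ where no confusion can arise. We first round the functions $P_c$.

\begin{itemize}
\item Choose $\xi$ uniformly from $[0,\kappa z)$, and let $S(y)=\int_0^y\mathbf 1\{(s+\xi)\bmod\kappa z<z\}\,ds$.
\item Let $\Theta(a,b)=a+S([b-a]_M)$.
\item For all $c,p\in V$, set $g_c(p)=\Theta\bigl(f^{i+1,j}_c(p),\,f^{i,j+1}_c(p)\bigr)$.
\end{itemize}

\begin{lemma}\label{lem:stair}
For every $c\in V$:
\begin{enumerate}
\item $g_c\ge P_c-3z$ on $V$, and $g_c\le P_c+3z$ on $Q_c$.
\item $g_c$ satisfies every arc whose LP value is $0$.
\item If $u\in Q_c$, then $\E\,\Phi_{ij}(\ex_e(g_c))\le C_{i+1,j}+C_{i,j+1}/\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $\Theta_0(a,b)=a+[b-a]_M/\kappa$. It is nondecreasing in both arguments, $1$-Lipschitz in $a$, and $(1/\kappa)$-Lipschitz in $b$. Also $|\Theta-\Theta_0|\le z$, since $|S(y)-y/\kappa|\le z$. So (F1) for the children gives $g_c\ge P_c-\Delta_{i+1}-\Delta_i/\kappa-z=P_c-3z$. In the same way, (F2) gives the upper bound on $Q_c$.

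2. Since $S$ is nondecreasing and $1$-Lipschitz, $\Theta$ is nondecreasing in both arguments. Moreover $\Theta(a+t,b+t)=\Theta(a,b)+t$. Write
\[
a=f^{i+1,j}_c(u),\qquad b=f^{i,j+1}_c(u),\qquad A=\ex_e(f^{i+1,j}_c),\qquad B=\ex_e(f^{i,j+1}_c).
\]
Then $g_c(v)\le\Theta(a+w_e+A,\ b+w_e+B)\le w_e+A+\Theta(a,b+B)$. Hence
\begin{equation}\label{eq:AU}
\ex_e(g_c)\le A+U,\qquad\text{where }U=S([b-a+B]_M)-S([b-a]_M).
\end{equation}
If $x_e=0$, then $A=B=0$ by (F3), and so $U=0$. The arc $e$ was arbitrary.

3. Condition on the functions of the children, which are independent of $\xi$. Then $U$ is the increase of $S$ over a fixed interval of some length $B'\le\min\{B,M\}$. Therefore
\[
0\le U\le B',\qquad \E_\xi U=\frac{B'}\kappa,\qquad \Pr_\xi[U>0]\le\frac{z+B'}{\kappa z}.
\]
It follows that
\[
\E_\xi\Phi_{ij}(U)\le\min\{1,B/\tau\}\,\frac{z+B'}{\kappa z}+(j+1)\frac{B'}{\kappa z}
\le\frac1\kappa\Bigl(\min\{1,B/\tau\}+(j+2)\frac{B'}{z}\Bigr)\le\frac{\Phi_{i,j+1}(B)}{\kappa}.
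\]
By~\eqref{eq:AU} and subadditivity, $\E\Phi_{ij}(\ex_e(g_c))\le\E\Phi_{i+1,j}(A)+\E\Phi_{i,j+1}(B)/\kappa$. Since $u\in Q_c$, the two expectations on the right are at most $C_{i+1,j}$ and $C_{i,j+1}$.
\end{proof}

\subsubsection{Envelope step}

By~\eqref{eq:dom}, on the set $T_c$ the function $h_c$ is the lower envelope of the functions $h_c(c')+P_{c'}$. We take the same envelope with $g_{c'}$ in place of $P_{c'}$. The center that attains the minimum at $u$ could then be correlated with the excess on $e$. Random shifts make this correlation negligible.

\begin{itemize}
\item For each $c'\in V$, independently draw an exponential random variable $\zeta_{c'}$ with mean $6z/\eta$. Let $\delta_{c'}=\min\{\zeta_{c'},\delta^*\}$, where $\delta^*=(6z/\eta)\ln(N/\eta)$.
\item For all $c,p\in V$, set
\[
f_c(p)=\min_{c'\in T_c}\bigl(h_c(c')-\delta_{c'}+g_{c'}(p)\bigr).
\]
\end{itemize}

Since $\ln(N/\eta)\le\ell+\ln(100\ell)\le1/(12\eta)$ and $\kappa\ge\eta^{-2}$, we have
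\begin{equation}\label{eq:shift}
\delta^*+6z\le\kappa z=\Delta .
\end{equation}

\begin{lemma}\label{lem:env}
The level $(i,j)$ is faithful, and $C_{ij}\le\exp(2\eta)\,\bigl(C_{i+1,j}+C_{i,j+1}/\kappa\bigr)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:stair}(1) and~\eqref{eq:dom}, $f_c\ge h_c-\delta^*-3z$. With~\eqref{eq:shift} this gives (F1). For $p\in T_c$, the choice $c'=p$ gives $f_c(p)\le h_c(p)+3z$, and hence (F2). A pointwise minimum of functions that satisfy an arc also satisfies it, so (F3) follows from Lemma~\ref{lem:stair}(2).

Now fix $c$ with $u\in T_c$. For $c'\in T_c$ define the score
\[
s(c')=h_c(c')-\delta_{c'}+P_{c'}(u).
\]
Let $s^*$ be the least score, and call $c'$ a \emph{candidate} if $s(c')\le s^*+6z$. The set of candidates depends only on the shifts, so it is independent of the functions $g_{c'}$. We prove three facts about it.

\emph{Every candidate $c'$ has $u\in Q_{c'}$.} We have $s^*\le s(u)\le h_c(u)$. So a candidate satisfies $h_c(c')+P_{c'}(u)\le h_c(u)+\delta^*+6z$, and we apply~\eqref{eq:shift} and~\eqref{eq:tight}.

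\emph{Every center $c'$ that attains the minimum in $f_c(u)$ is a candidate.} A center of score $s^*$ is a candidate. By the first fact and Lemma~\ref{lem:stair}(1), $f_c(u)\le s^*+3z$. By the same lemma, $f_c(u)\ge s(c')-3z$.

\emph{The expected number of candidates is at most $\exp(2\eta)$.} Fix $c'$ and all the other shifts. There is a threshold $t$ (possibly $-\infty$) such that $c'$ is the unique center of least score exactly when $\delta_{c'}>t$, and is a candidate exactly when $\delta_{c'}\ge t-6z$. For the exponential distribution,
\[
\Pr[\delta_{c'}\ge t-6z]\le\Pr[\zeta_{c'}\ge t-6z]\le\exp(\eta)\Pr[\zeta_{c'}>t]\le\exp(\eta)\bigl(\Pr[\delta_{c'}>t]+\eta/N\bigr).
\]
Average over the other shifts and sum over $c'$. At most one center is the unique minimizer, so the sum is at most $\exp(\eta)(1+\eta)\le\exp(2\eta)$.

If $c'$ attains the minimum in $f_c(u)$, then $\ex_e(f_c)\le\ex_e(g_{c'})$. Using the first two facts and independence, we get
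\[
\E\,\Phi_{ij}(\ex_e(f_c))\le\sum_{c'\in T_c\,:\ u\in Q_{c'}}\Pr[c'\text{ is a candidate}]\cdot\E\,\Phi_{ij}(\ex_e(g_{c'})).
\]
The third fact and Lemma~\ref{lem:stair}(3) complete the proof.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Lemmas~\ref{lem:first} and~\ref{lem:env}, every level is faithful. Property (F3) at level $(0,0)$ is part (a).

For part (b), let $K_{ij}=\theta_{ij}C_{ij}$. We have $\theta_{i+1,j}=(1-\eta)\theta_{ij}$ and $\theta_{i,j+1}=(1-\eta)\theta_{ij}/\kappa$. So at a non-terminal level, Lemma~\ref{lem:env} gives
\[
K_{ij}\le\exp(4\eta)\,(K_{i+1,j}+K_{i,j+1}).
\]
By Lemma~\ref{lem:first}, Pascal's identity and downward induction on $i+j$,
\[
K_{ij}\le\exp\bigl(4\eta(I+J-i-j)\bigr)\binom{I+J-i-j}{I-i}\cdot2\kappa\Lambda'(x_e+1/N).
\]
Recall that $I+J\le1/\eta$ and $\theta_{00}=1/2$, and note that $\Lambda'\le2\Lambda/\eta=8\kappa^3/\eta^3$. Hence
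\[
C_{00}\le32\exp(4)\,\kappa^4\eta^{-3}\binom{I+J}{I}(x_e+1/N)\le\beta\,(x_e+1/N),
\]
where we used $32\exp(4)\le\eta^{-2}\le\kappa$. By Claim~\ref{clm:basic}(2), $T^{00}_c=V$ for every $c$. Therefore
\[
\E\min\{1,\ex_e(\psi)/\tau\}\le\E\,\Phi_{00}(\ex_e(\psi))\le C_{00},
\]
which proves part (b).

It remains to choose $\kappa$. If $\kappa=\max\{\eta^{-2},2^{\lceil\sqrt\ell\rceil}\}$, then $I+J=O(\sqrt\ell)$, and
\[
\beta\le\kappa^7\,2^{I+J}=2^{O(\sqrt\ell)}.
\]
If $\kappa=\max\{\eta^{-2},2^{\lceil\sqrt{\log k\log\ell}\rceil}\}$, then $I\le22+2\sqrt{\log k/\log\ell}$, and
\[
\beta\le\kappa^7(\ell+1)^I=\ell^{O(1)}\,2^{O(\sqrt{\log k\log\ell})}.
\]
The better of the two choices gives~\eqref{eq:beta}. There are $O(\ell^2)$ levels, and each takes polynomial time.\footnote{The real random variables can be sampled with polynomially many bits. Part (a) holds for all values of the samples. Changing every sample by at most $\eps$ changes $\psi$ by at most $2(I+J)\eps$, and for small $\eps$ this is absorbed by the slack in our bound on $C_{00}$.}
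\end{proof}

\section{Length-Bounded Cut and DAG Vertex Deletion}\label{sec:lbc}

For unit lengths, one application of Theorem~\ref{thm:round} suffices.

\begin{proof}[Proof of Theorem~\ref{thm:lbc}]
Let $H$ be the instance given by Lemma~\ref{lem:red}, and let $N$ and $\opt$ refer to $H$. We may assume that $L+1\le N$. Put $D=L+1$ and $k=D^2$. Guess the largest cost $\gamma\le\opt$ of an arc in an optimal solution, by trying all finite arc costs.

Find an LP solution of range $D$ that has $x_e=0$ whenever $\cost(e)>\gamma$ and, subject to this, minimizes
\[
\lp=\sum_{e\,:\ \cost(e)\le\gamma}\cost(e)\,x_e.
\]
For the correct guess, Lemma~\ref{lem:red}(i) and Claim~\ref{clm:relax} give $\lp\le\opt$. Sample $\psi$ from Theorem~\ref{thm:round}, and let $F=\{e:\ex_e(\psi)>\tau\}$. By part (a), $F$ contains only arcs of cost at most $\gamma$. By part (b), its expected cost is at most $\beta(\lp+\gamma)$. We resample until the cost is at most $2\beta(\lp+\gamma)$, which takes at most two trials in expectation. For the correct guess the cost is then at most $4\beta\cdot\opt$.

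Suppose that $H-F$ has a negative cycle. By Lemma~\ref{lem:red}(ii), it has one with at most $D$ arcs of finite cost. Each of these has excess at most $\tau\le1/(16D)$, and the other arcs have excess $0$. By~\eqref{eq:cycle} the cycle has weight greater than $-1$. This is impossible, since weights are integers. So $F$ is feasible for every guess, and we return the cheapest set found. The ratio follows from~\eqref{eq:beta} with $k=(L+1)^2$.
\end{proof}

\section{Negative Cycle Deletion}\label{sec:ncd}

For general weights we work in phases. Each phase halves the total excess of a potential that we maintain. The total excess also bounds the range of labels that the LP needs. This is why the precision of a phase, and with it the number $I$, depends on $k$ and not on $N$ or $W$.

\begin{proof}[Proof of Theorem~\ref{thm:ncd}]
Assume that $G$ has a negative cycle, and fix an optimal solution $F^*$. Guess $k=|F^*|$ and the largest cost $\gamma\le\opt$ of an arc in $F^*$. There are at most $N^2$ guesses, and we return the cheapest solution found.

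We maintain a set $F$ of deleted arcs, a function $\varphi:V\to\R$, and a number $\Gamma$ such that
\begin{equation}\label{eq:inv}
\sum_{e\notin F}\ex_e(\varphi)\le\Gamma .
\end{equation}
Initially $F=\emptyset$, $\varphi=0$ and $\Gamma=NW$. We stop as soon as $\Gamma<1$. At that point $G-F$ has no negative cycle, by~\eqref{eq:cycle} and the integrality of the weights. A phase proceeds as follows.

\begin{itemize}
\item Let $D=8N$ and $\mu=\Gamma/D$. Give each arc $e=(u,v)$ of $G-F$ the weight
\[
w'_e=\bigl\lceil(w_e+\varphi(u)-\varphi(v))/\mu\bigr\rceil ,
\]
and write $\ex'$ for excess with respect to $w'$.
\item For $(G-F,w')$, find an LP solution of range $D$ with $\sum_ex_e\le k$ and with $x_e=0$ whenever $\cost(e)>\gamma$. Subject to this, minimize $\lp=\sum_{e:\,\cost(e)\le\gamma}\cost(e)x_e$. If there is no such solution, abandon the guess.
\item Sample $\psi$ from Theorem~\ref{thm:round}, and let $F'=\{e\notin F:\ex'_e(\psi)>\tau\}$. Resample until
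\begin{equation}\label{eq:accept}
\cost(F')\le3\beta(\lp+\gamma)\qquad\text{and}\qquad\sum_{e\notin F\cup F'}\ex'_e(\psi)\le 3D/8 .
\end{equation}
\item Replace $F$ by $F\cup F'$, replace $\varphi$ by $\varphi+\mu\psi$, and replace $\Gamma$ by $\Gamma/2$.
\end{itemize}

We first bound the number of trials. As in Section~\ref{sec:lbc}, $\E\cost(F')\le\beta(\lp+\gamma)$. The second sum in~\eqref{eq:accept} is at most $\tau\sum_e\min\{1,\ex'_e(\psi)/\tau\}$, so its expectation is at most $\tau\beta(k+1)\le D/8$. By Markov's inequality, each trial is accepted with probability at least $1/3$.

Next we check that~\eqref{eq:inv} is preserved. Since $\mu w'_e\le w_e+\varphi(u)-\varphi(v)+\mu$, every remaining arc has $\ex_e(\varphi+\mu\psi)\le\mu(1+\ex'_e(\psi))$. The new total excess is therefore at most $\mu(N+3D/8)=\Gamma/2$.

Finally we bound the cost for the correct guess. Consider the graph $G-F-F^*$ at the start of a phase. Each of its cycles $C$ has $w'(C)\ge w(C)/\mu\ge0$. Each of its arcs has $w'_e\ge-\ex_e(\varphi)/\mu$, so by~\eqref{eq:inv} each of its paths has $w'$-weight at least $-\Gamma/\mu=-D$. By Claim~\ref{clm:relax}, the LP is feasible and $\lp\le\opt$. So a phase deletes arcs of total cost at most $6\beta\cdot\opt$. There are at most $\log(NW)+1$ phases, and the theorem follows from~\eqref{eq:beta}.
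\end{proof}

\section{Discussion}

Our results rule out a polynomial approximation threshold for LBC, but they do not determine the threshold. We do not know whether a polylogarithmic ratio is always possible. If $\kappa$ is polylogarithmic, then the only superpolylogarithmic factor in $\beta$ is $\binom{I+J}{I}$. It appears because the same LP value $x_e$ is charged in both children of every level. Either a way to divide this charge or a matching integrality gap would be interesting.

The factor $\log(NW)$ in Theorem~\ref{thm:ncd} comes from paying for every scale separately. The ratio is $N^{o(1)}$ whenever $\log W=N^{o(1)}$, but we obtain no subpolynomial bound for exponentially large weights.

\appendix

\section{Proof of Lemma~\ref{lem:red}}\label{app:red}

Start with the directed edge version of LBC. Use the lengths as weights, after lowering any length above $L+1$ to $L+1$. Add an arc $(t,s)$ of weight $-(L+1)$ and infinite cost. The negative cycles are exactly the $s$--$t$ paths of length at most $L$, closed by this arc. So the two instances have the same solutions of finite cost.

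If the graph is undirected, first replace every edge by two opposite arcs with the same length and cost. A solution of LBC gives a solution of NCD by deleting both copies of each edge. In the other direction, delete an edge if either copy is deleted. For the vertex version, split each non-terminal vertex $v$ into an arc $(v^-,v^+)$ of weight $0$ and cost $\cost(v)$. The original arcs enter $v^-$, leave $v^+$, and get infinite cost.

In all cases $(t,s)$ is the only negative arc, and a path uses it at most once. This gives (i). With unit lengths, an $s$--$t$ path of length at most $L$ has at most $L$ edges and fewer than $L$ inner vertices. This gives (ii).

For DVD, split each vertex $v$ into an arc $(v^-,v^+)$ of weight $-1$ and cost $\cost(v)$. Replace each original arc $(u,v)$ by an arc $(u^+,v^-)$ of weight $0$. Add a vertex $r$, with arcs $(r,v^-)$ of weight $0$ and $(v^+,r)$ of weight $L$ for all $v$. All arcs other than the split arcs get infinite cost. Every cycle passes through $r$ and corresponds to a path of the DAG. If that path has $p$ vertices, the cycle has weight $L-p$. So again the solutions of finite cost coincide.

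A path with more than $L$ vertices contains one with exactly $L+1$ vertices, which gives (ii). For (i), suppose that $H-F$ has no negative cycle. Then a path that avoids $r$ has weight at least $-L$. A path through $r$ consists of at most two such pieces, and if there are two, it also uses an arc of weight $L$. So its weight is at least $-L$ as well. \qed

\end{document}
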